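# MEASURE-THEORETIC CLASSIFICATION OF THE EXACT ENDOMORPHISMS OF NILMANIFOLDS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We classify the exact endomorphisms of compact nilmanifolds up to isomorphism of measure preserving maps. The degree and the affine conjugacy class of a certain quotient, the core, form a complete set of invariants. The main step is that every measurable factor map onto a core is affine. In particular, the measurable dynamics of a single non-invertible map may determine the nilpotent group and the lattice on which it is defined.

## 1. Introduction

Let $N$ be a connected, simply connected nilpotent Lie group, $\Gamma\subset N$ a lattice and $\mu$ the Haar probability of $X=N/\Gamma$. An automorphism $A$ of $N$ with $A(\Gamma)\subset\Gamma$ induces a map
$$A:X\to X,\qquad g\Gamma\mapsto A(g)\Gamma,$$
called an *endomorphism* of $X$. It preserves $\mu$ and is a covering of degree $\deg A=[\Gamma:A\Gamma]$. Following Rokhlin [Ro], it is *exact* if $\bigcap_nA^{-n}\mathcal B$ is trivial, where $\mathcal B$ is the Borel $\sigma$-algebra.

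Let $B$ be an endomorphism of a second nilmanifold $Y=M/\Lambda$. A *factor map* is a measurable $\varphi:X\to Y$ that carries Haar measure to Haar measure and satisfies $\varphi\circ A=B\circ\varphi$ almost everywhere. An *isomorphism* is a factor map that is invertible modulo null sets. A map is *affine* if it has the form $g\Gamma\mapsto a\theta(g)\Lambda$, with $a\in M$ and $\theta:N\to M$ a homomorphism such that $\theta(\Gamma)\subset\Lambda$.

In degree one, measure theory forgets almost all of the algebra. Ergodic automorphisms are Bernoulli, by Katznelson [Ka] for tori and by Gorodnik and Spatzier [GS] for nilmanifolds, so entropy classifies them [O]. Non-invertible maps have further invariants [PW], and much less is known about them. For tori, Krzyżewski [Kr] found the exact ones. Mihailescu proved, with the criterion of Hoffman and Rudolph [HR], that the expanding ones are one-sided Bernoulli shifts [M2], and that the other hyperbolic ones are not [M1]. A recent account, with further results on generators, is Leuridan's [Le]. These works compare a toral endomorphism with a Bernoulli shift. They leave the following problem open.

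**Question 1.** *When are two exact endomorphisms of nilmanifolds isomorphic?*

We give a complete answer. Call a closed connected subgroup of $N$ *rational* if it meets $\Gamma$ in a lattice. Consider the rational, normal, $A$-invariant subgroups on whose Lie algebra all the eigenvalues of $A$ have modulus greater than one. There is a largest such subgroup $E$. The endomorphism induced on $N/E\Gamma$ will be called the *core* of $A$, and we say that $A$ is *reduced* if $E$ is trivial. A core is always reduced.

**Theorem 1.1.** *Let $A$ and $B$ be exact endomorphisms of nilmanifolds, with $B$ reduced. Then any factor map from $A$ to $B$ coincides almost everywhere with an affine map.*

**Theorem 1.2.** *An exact endomorphism of a nilmanifold is isomorphic to the product of its core and a uniform one-sided Bernoulli shift. Two such endomorphisms are isomorphic if and only if they have the same degree and their cores are conjugate by an affine diffeomorphism.*

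Either factor of the product may be a point.

**Corollary 1.3.** *Let $A$ be an exact endomorphism of a nilmanifold.*

1. *$A$ is one-sided Bernoulli if and only if it is expanding.*
2. *If $A$ is reduced, its measurable centralizer is countable, and every reduced exact endomorphism isomorphic to $A$ is defined on a nilmanifold diffeomorphic to $X$.*

The normality of $E$ in the definition of the core is essential. An expanding rational direction splits off as a Bernoulli shift when it is central, but it may be rigid when it is not. In Appendix B we give an endomorphism of the Heisenberg manifold that is isomorphic to a toral one. We also give infinitely many pairwise non-isomorphic endomorphisms in dimension six that come from one automorphism of one Lie group. Each of them is a finite-to-one factor of all the others.

Conclusions like that of Theorem 1.1 are classical for continuous conjugacies (Walters [W]), for unipotent maps, which have zero entropy (Parry [P]), and for higher rank actions (Katok, Katok and Schmidt [KKS]). Here we have one hyperbolic map, and the rigidity comes from its non-invertibility. We do not treat endomorphisms that are neither exact nor invertible.

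Let us describe the proof. If $A^mx=A^mx'$, then $\varphi(x)$ and $\varphi(x')$ differ, on the right, by an element of $B^{-m}\Lambda$. We call it their relative position. By a Diophantine estimate, it can be recovered from $O(m)$ steps of the *backward* itineraries of the two points. Moving $x$ and $x'$ by the same element of the unstable group hardly changes these itineraries, so it produces only $o(m)$ entropy in the relative position (Section 3).

On the other hand, the relative position governs the *forward* orbits of the two points. If $\varphi$ did not respect parallelepipeds, we could encode a number of random bits proportional to $m$ in the unstable displacement and read them from relative positions. So $\varphi$ respects parallelepipeds, and this makes it continuous (Section 4). In Section 5 we split off the expanding part.

Several tools are borrowed. The Liouville argument in Appendix A is of the kind used in [Ka], although here the estimate may fail at some points and we prove it at most points. The parallelepipeds are those of Host and Kra [HK], and their use to obtain continuity follows the theory of nilspaces of Antolín Camarena and Szegedy [AS]. The splitting in Section 5 is an easy case of the method of Lind [Li], also used in [Kr] and [Le].

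## 2. Preliminaries

Lie algebras are denoted by gothic letters, and $A$ also denotes the induced map of $\mathfrak n$. We write $N=N_1\supset N_2\supset\cdots$ for the lower central series.

We use the following facts from Malcev's theory, see [CG, Chapter 5]. The rational span of $\log\Gamma$ is a rational form of $\mathfrak n$, and $\log\Gamma$ has bounded denominators in any rational basis. A connected subgroup is rational exactly when its Lie algebra is spanned by rational vectors. Thus the center and the $N_i$ are rational, and so are intersections and normal closures of rational subgroups and the groups they generate. A homomorphism $\Gamma\to\Lambda$ extends uniquely to a homomorphism $N\to M$.

The eigenvalues of $A$ are algebraic integers, because $A$ preserves a lattice in each $N_i/N_{i+1}$. They are products of eigenvalues of $A$ on $N/N_2$.

**Lemma 2.1.** *The following are equivalent:*

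1. *$A$ is exact;*
2. *no eigenvalue of $A$ is an algebraic unit;*
3. *$\Gamma_\infty=\bigcup_{m\ge0}A^{-m}\Gamma$ is dense in $N$.*

*In this case $A$ is hyperbolic, that is, it has no eigenvalue of modulus one.*

*Proof.* For tori the equivalence of 1 and 2 is Krzyżewski's theorem [Kr]. If $A$ is exact, so is its toral factor $N/N_2\Gamma$. A product of algebraic integers is a unit only if all of them are units, so 2 holds.

Assume 2, and identify $N/N_2$ and the image of $\Gamma$ with $\mathbb R^d$ and $\mathbb Z^d$. The characters that vanish on the image of $\Gamma_\infty$ form the group $\bigcap_m(A^t)^m\mathbb Z^d$. The map $A^t$ is an automorphism of this group, so the group is zero. Hence $\Gamma_\infty$ is dense modulo $N_2$. The last nontrivial term $N_s$ is generated by the iterated commutators of $s$ elements, and these depend only on the classes modulo $N_2$. So the closure of $\Gamma_\infty$ contains $N_s$, and 3 follows by induction on $s$.

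If 3 holds, a tail measurable function lifts to a function on $N$ that is right invariant under a dense subgroup. It is therefore constant, which gives 1.

Finally, an algebraic integer with $\zeta\bar\zeta=1$ is a unit. $\square$

From now on $A$ and $B$ are exact. Write $\mathfrak n=\mathfrak n^u\oplus\mathfrak n^s$ and $\mathfrak m=\mathfrak m^u\oplus\mathfrak m^s$ for the splittings into the unstable and stable subalgebras, and $v^s$ for the stable component of a vector. Put $U=\exp\mathfrak n^u$.

*The only rational subgroup containing $U$ is $N$.* Indeed, the smallest one has an $A$-invariant Lie algebra $\mathfrak h$. If $\mathfrak h\ne\mathfrak n$, the determinant of $A$ on $\mathfrak n/\mathfrak h$ would be a nonzero integer of modulus less than one.

The next lemma is a version of the theorem of Walters.

**Lemma 2.2.** *A continuous map $\varphi:X\to Y$ with $\varphi\circ A=B\circ\varphi$ is affine. It can be written $\varphi(g\Gamma)=a\theta(g)\Lambda$, where $\theta'=a\theta(\cdot)a^{-1}$ satisfies $\theta'\circ A=B\circ\theta'$.*

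*Proof.* Take a lift $\tilde\varphi:N\to M$. There are a homomorphism $\theta:\Gamma\to\Lambda$ and $\delta\in\Lambda$ such that
$$\tilde\varphi(g\gamma)=\tilde\varphi(g)\theta(\gamma),\qquad \tilde\varphi(Ag)=B(\tilde\varphi(g))\delta .$$
Extend $\theta$ to $N$. The two equations give $\theta(Ag)=\delta^{-1}B(\theta(g))\delta$ on $\Gamma$, and hence on $N$.

The map $\psi(g)=\tilde\varphi(g)\theta(g)^{-1}$ is right $\Gamma$-invariant, so it is bounded, and $\psi(Ag)=B(\psi(g))\delta$. Put $a=\psi(1)$, so that $a=B(a)\delta$. Then
$$B^n(\psi(g)a^{-1})=\psi(A^ng)a^{-1}\qquad(n\in\mathbb Z).$$
The only bounded orbit of $B$ in $M$ is the identity. Hence $\psi\equiv a$. The last assertion follows from $\delta=B(a)^{-1}a$. $\square$

We also need the Mautner phenomenon on nilmanifolds.

**Lemma 2.3.** *Let $H\subset N$ be a closed connected subgroup and $K$ the smallest rational normal subgroup containing it. Let $F$ be a measurable map from $X$ to a compact metric space. If $F(hx)=F(x)$ almost everywhere for each $h\in H$, then the same holds for each $h\in K$.*

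*Proof.* By Ratner's theorem [Ra], an ergodic $H$-invariant probability is the invariant measure of a closed orbit $H'g\Gamma$, with $H'\supset H$ closed and connected. The group $g^{-1}H'g$ is then rational.

There are countably many rational subgroups $L$, and for each of them the condition $g^{-1}Hg\subset L$ is algebraic in $g$. So, for almost every $g$, a rational subgroup containing $g^{-1}Hg$ contains all the conjugates of $H$. It then contains $K$, because the largest ideal inside a rational subalgebra is rational.

Thus almost every $H$-ergodic component of $\mu$ is $K$-invariant. Since $F$ is constant on almost every component, the lemma follows. $\square$

Let us now recall the parallelepipeds, or *cubes*, of [HK]. Put $V_k=\{0,1\}^k$. For $g\in N$ and $F\subset V_k$, let $g^F\in N^{V_k}$ have coordinates $g$ on $F$ and $1$ elsewhere. The elements $g^{V_k}$ form the diagonal $\Delta$, and $N$ will always act on $X^{V_k}$ through $\Delta$.

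Let $N^{[k]}$ be the group generated by $\Delta$ and the $g^F$ with $F$ a facet of $V_k$. Let $K^{[k]}$ be the normal closure of $\Delta$ in $N^{[k]}$. Both are rational, and invariant under $A$ acting on each coordinate. The image of $N^{[k]}$ in $X^{V_k}$ is the nilmanifold
$$X^{[k]}=N^{[k]}/\Gamma^{[k]},\qquad \Gamma^{[k]}=N^{[k]}\cap\Gamma^{V_k}.$$
We denote its Haar probability by $\mu^{[k]}$. By Lemma 2.1, $A$ is exact on $X^{[k]}$. Affine maps clearly send cubes to cubes.

**Lemma 2.4.** *For $k\ge1$ the following hold.*

1. *$X^{[k+1]}=\{(c,c'):c\in X^{[k]},\ c'\in K^{[k]}c\}$. Under $\mu^{[k+1]}$, the cube $c$ has law $\mu^{[k]}$ and $c'$ is uniformly distributed on the compact orbit $K^{[k]}c$.*
2. *$N^{[k]}$ contains $(N_k)^{V_k}$.*
3. *Under $\mu^{[k]}$, two distinct coordinates have joint law $\mu\times\mu$.*
4. *If $N_k$ is trivial, the coordinate of a point of $X^{[k]}$ at $\mathbf 1=(1,\dots,1)$ is a continuous function of the other coordinates.*

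*Proof.* The group $N^{[k+1]}$ is generated by $\{1\}\times\Delta$ and the pairs $(g,g)$ with $g\in N^{[k]}$. So it consists of the pairs $(g,\kappa g)$ with $\kappa\in K^{[k]}$. The measure described in 1 is invariant under this group, and 1 follows.

Item 2 comes from $[g^F,h^{F'}]=[g,h]^{F\cap F'}$, since each vertex is the intersection of $k$ facets. Item 3 holds because two distinct vertices lie in opposite facets.

For 4 we use the normal form of [HK, Section 11] and [GT, Appendix E]: with $N_0=N$, every $g\in N^{[k]}$ can be written
$$g=\prod_{\alpha\in V_k}(h_\alpha)^{\{\omega\,:\,\omega\ge\alpha\}},\qquad h_\alpha\in N_{|\alpha|},$$
the product being taken in lexicographic order. Suppose that all the coordinates of $g$ other than $g_{\mathbf 1}$ lie in $\Gamma$. By induction on $\alpha$ we get $h_\alpha\in\Gamma$ for $\alpha\ne\mathbf 1$. As $h_{\mathbf 1}=1$, we also have $g_{\mathbf 1}\in\Gamma$. So forgetting the last coordinate is injective on the compact set $X^{[k]}$. $\square$

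Finally, $H$ will denote Shannon entropy from here on, and $h(p)=-p\log p-(1-p)\log(1-p)$. We use Fano's inequality: if a random variable with $q\ge2$ possible values can be guessed from $\xi$ with probability of error $p$, then its entropy given $\xi$ is at most $h(p)+p\log(q-1)$.

## 3. Relative positions

In this section and the next one, $B$ is reduced and $\varphi:X\to Y$ is a factor map. Fix a bounded Borel fundamental domain $\mathcal D\subset M$, and let $\tilde y\in\mathcal D$ be the lift of $y\in Y$. Define the *relative position*
$$r(x,x')=\widetilde{\varphi(x)}^{\,-1}\,\widetilde{\varphi(x')} .$$
Suppose that $A^mx=A^mx'$, and that $\varphi\circ A=B\circ\varphi$ holds along the orbits of $x$ and $x'$. Then $r(x,x')\in B^{-m}\Lambda$. All the points to which we apply $\varphi$ will be random points with law $\mu$, so the second condition holds almost surely.

For a compact set $Q\subset M$ we have
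$$\#(B^{-m}\Lambda\cap Q)\le C_Q(\deg B)^m, \tag{1}$$
since $B^{-m}\Lambda$ is a union of $(\deg B)^m$ cosets of $\Lambda$. So the entropy of $r$ is at most linear in $m$. The purpose of this section is to show that unstable displacements produce much less than that.

**Proposition 3.1.** *Let $\Omega\subset U$ be compact. There is a sequence $\varepsilon_m\to0$ with the following property. Let $\xi$ be a random variable, and let $x,x'$ be functions of $\xi$, both with law $\mu$, such that $A^mx=A^mx'$. Let $u$ be a random element of $\Omega$ independent of $\xi$. Then*
$$H\big(r(ux,ux')\mid\xi\big)\le\varepsilon_m\,m .$$

The hypothesis that $B$ is reduced enters only through the next lemma, which is proved in Appendix A.

**Lemma 3.2.** *Let $Q\subset M$ be compact. Given $C_0>0$, let $\mathcal E_m$ be the set of $g\in Q$ for which there is $\delta\in B^{-m}\Lambda\cap Q$, $\delta\neq1$, with*
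$$\big\|\big(\log(g\delta g^{-1})\big)^s\big\|\le e^{-C_0m}.$$
*If $C_0$ is large enough, the Haar measure of $\mathcal E_m$ tends to zero as $m\to\infty$.*

We apply it to a compact set $Q$ containing $\mathcal D$, $\mathcal D^{-1}\mathcal D$ and $\mathcal D^{-1}\mathcal D\mathcal D^{-1}\mathcal D$.

Choose $\rho>0$ such that, for every $y\in Y$, the map $v\mapsto\exp(v)y$ is injective on the ball $\|v\|\le(1+\|B\|)\rho$. Cutting $\mathcal D$ into small pieces, we get a finite Borel partition $\mathcal P$ of $Y$ such that $\|\log(\tilde z\tilde y^{-1})\|\le\rho$ whenever $y$ and $z$ lie in the same atom.

A *history* of length $n$ of $y$ is a sequence $y=y_0,y_1,\dots,y_n$ with $By_i=y_{i-1}$. Its *name* is the sequence of atoms $\mathcal P(y_i)$.

**Lemma 3.3.** *There is an integer $C_1$ such that the following holds for all $m\ge1$. Let $B^my=B^my'$ and $B^mz=B^mz'$, with $\tilde y\notin\mathcal E_m$. Suppose that $y$ and $z$ have histories of length $C_1m$ with the same name, and that so do $y'$ and $z'$. Then $\tilde y^{-1}\tilde y'=\tilde z^{-1}\tilde z'$.*

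*Proof.* Put $n=C_1m$ and $v_i=\log(\tilde z_i\tilde y_i^{-1})$. Then $z_{i-1}$ equals both $\exp(v_{i-1})y_{i-1}$ and $\exp(Bv_i)y_{i-1}$. By the choice of $\rho$, $v_{i-1}=Bv_i$. Therefore $v_0=B^nv_n$, and
$$\|v_0^s\|\le C\sigma^n$$
for constants $C$ and $\sigma<1$.

Thus $g=\tilde z\tilde y^{-1}$ lies within $O(\sigma^n)$ of a fixed compact subset of the group $\exp\mathfrak m^u$. The same holds for $g'=\tilde z'\tilde y'^{-1}$, and hence for $g^{-1}g'$. Now
$$\delta=(\tilde z^{-1}\tilde z')(\tilde y^{-1}\tilde y')^{-1}$$
belongs to $B^{-m}\Lambda\cap Q$, and $\tilde y\delta\tilde y^{-1}=g^{-1}g'$. If $C_1$ is large, the stable component of $\log(\tilde y\delta\tilde y^{-1})$ has norm at most $e^{-C_0m}$. Since $\tilde y\notin\mathcal E_m$, we conclude that $\delta=1$. $\square$

*Proof of Proposition 3.1.* Put $n=C_1m$. Choose histories $(x_i)$ and $(x'_i)$ of $x$ and $x'$ under $A$, taking at each step a preimage uniformly at random, independently of $u$. Each $x_i$ and $x_i'$ has law $\mu$. Let $\hat\xi$ consist of $\xi$ and these two histories. The variable $r=r(ux,ux')$ is a function of $(u,\xi)$, and $u$ is independent of $\hat\xi$. So $H(r\mid\xi)=H(r\mid\hat\xi)$.

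The points $y_i=\varphi(A^{-i}(u)x_i)$ form a history of $y=\varphi(ux)$. The probability that $\mathcal P(y_i)\ne\mathcal P(\varphi(x_i))$ is at most
$$p_i=\sup_{w\in\Omega}\ \mu\big\{z:\mathcal P(\varphi(A^{-i}(w)z))\ne\mathcal P(\varphi(z))\big\}.$$
The sets $A^{-i}(\Omega)$ shrink to the identity, and translations act continuously on $L^1(\mu)$. So $p_i\to0$. By Fano's inequality,
$$H(\mathcal P(y_i)\mid\hat\xi)\le\eta_i,$$
where $\eta_i\to0$ depends only on $\varphi$, $\mathcal P$ and $\Omega$. The same bound holds for the corresponding history of $y'=\varphi(ux')$.

Note that $A^m(ux)=A^m(ux')$, so $B^my=B^my'$. By Lemma 3.3, the two names determine $r$ on the event $\tilde y\notin\mathcal E_m$. Using (1) on the complementary event, we obtain
$$H(r\mid\hat\xi)\le2\sum_{i=0}^{C_1m}\eta_i+\log2+\mathbb P(\tilde y\in\mathcal E_m)\,\log\big(C_Q(\deg B)^m\big).$$
As $y$ is Haar distributed, Lemma 3.2 shows that the right hand side is $o(m)$. It does not depend on $\xi$ or $u$. $\square$

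## 4. An invariance property of the factor map

Here we prove Theorem 1.1. Let $Y_k=M/M_{k+1}\Lambda$, and let $\varphi_k:X\to Y_k$ be the composition of $\varphi$ with the projection. The space $Y_0$ is a point, and $Y_k=Y$ for large $k$. So it is enough to prove the following.

**Theorem 4.1.** *Let $k\ge1$. If $\varphi_{k-1}$ is affine almost everywhere, then so is $\varphi_k$.*

Let $X_0$ be a Borel set of full measure on which $\varphi_{k-1}$ agrees with an affine map. Take $c\in X^{[k]}$ with all its coordinates in $X_0$. Applying $\varphi_{k-1}$ to each coordinate gives a point of $Y_{k-1}^{[k]}$. By Lemma 2.4(2), $Y_k^{[k]}$ is the whole preimage of $Y_{k-1}^{[k]}$ in $Y_k^{V_k}$. Hence $\varphi_k(c)\in Y_k^{[k]}$.

Let $\chi:Y_k^{[k]}\to W$ be the quotient map by the normal closure of the diagonal, and give the compact nilmanifold $W$ a metric $d$. Define
$$\Phi(c)=\chi(\varphi_k(c)).$$
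Every $\Delta$-invariant probability on $X^{[k]}$ has all its marginals equal to $\mu$. So $\Phi$ is defined almost everywhere for each of these measures.

**Proposition 4.2.** *For every $w\in U$ we have $\Phi(wc)=\Phi(c)$ for $\mu^{[k]}$-almost every $c$.*

We first deduce the theorem from this proposition.

*Proof of Theorem 4.1.* A rational normal subgroup of $N^{[k]}$ that contains the diagonal copy of $U$ contains $\Delta$, and so it contains $K^{[k]}$. By Lemma 2.3, $\Phi$ is invariant under $K^{[k]}$. Now apply Lemma 2.4(1) to $X$ and to $Y_k$. It follows that
$$\varphi_k(c)\in Y_k^{[k+1]}\qquad\text{for }\mu^{[k+1]}\text{-almost every }c. \tag{2}$$

Fix $\varepsilon>0$. By Lemma 2.4(4) there is $\tau>0$ with the following property: if two cubes of $Y_k^{[k+1]}$ are $\tau$-close at all the vertices other than $\mathbf 1$, then they are $\varepsilon$-close at $\mathbf 1$. For all $g$ in a neighborhood of the identity,
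$$\mu\{x:\operatorname{dist}(\varphi_k(gx),\varphi_k(x))\ge\tau\}<2^{-k-1}.$$

Fix such a $g$ and condition $\mu^{[k+1]}$ on $c_{\mathbf 1}=x$. For almost every $x$, (2) holds almost surely for both $c$ and $gc$, and each of the other $2^{k+1}-1$ coordinates has law $\mu$, by Lemma 2.4(3). So, with positive conditional probability, $\varphi_k(c)$ and $\varphi_k(gc)$ are cubes that are $\tau$-close at all those vertices. Therefore
$$\operatorname{dist}(\varphi_k(gx),\varphi_k(x))\le\varepsilon\qquad\text{for almost every }x.$$

Embed $Y_k$ in a Euclidean space and convolve $\varphi_k$ with an approximate identity of $N$. By the last estimate, the resulting continuous maps converge to $\varphi_k$ in $L^\infty$. So $\varphi_k$ agrees almost everywhere with a continuous map. This map intertwines the endomorphisms everywhere, and it is affine by Lemma 2.2. $\square$

To prove Proposition 4.2 we approximate $\mu^{[k]}$ by measures to which Section 3 applies. Let $\lambda_m$ be the uniform probability on the finite set $A^{-m}\Gamma^{[k]}/\Gamma^{[k]}$. It is invariant under the diagonal action of $\Gamma$, so we may define
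$$\mu_m=\int_X g_*\lambda_m\;d\mu(g\Gamma).$$

**Lemma 4.3.** *The following properties hold.*

1. *$\mu_m$ is $\Delta$-invariant, and $A_*\mu_m=\mu_{m-1}$ for $m\ge1$.*
2. *For $\mu_m$-almost every $c$, all the coordinates of $c$ have the same image under $A^m$.*
3. *For $w\in N$, the law of $(\Phi(c),\Phi(wc))$ under $\mu_m$ converges weakly to its law under $\mu^{[k]}$.*
4. *For $\eta>0$, $\ \sup_m\mu_m\{c:d(\Phi(gc),\Phi(c))\ge\eta\}\to0$ as $g\to1$ in $N$.*

*Proof.* The first two items follow from the definition, since $A_*\lambda_m=\lambda_{m-1}$ and $\lambda_0$ is the unit mass at the base point.

Any weak limit of the $\lambda_m$ is invariant under $\bigcup_mA^{-m}\Gamma^{[k]}$, which is dense in $N^{[k]}$ by Lemma 2.1. So $\lambda_m\to\mu^{[k]}$, and consequently $\mu_m\to\mu^{[k]}$.

Given $\varepsilon>0$, Lusin's theorem provides a compact set $X_\varepsilon\subset X_0$, of measure greater than $1-\varepsilon$, on which $\varphi_k$ is continuous. Then $\Phi$ is uniformly continuous on $X^{[k]}\cap X_\varepsilon^{V_k}$. This set has measure at least $1-2^k\varepsilon$ for every $\Delta$-invariant probability, and 4 follows.

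Let $F$ be a continuous function on $W\times W$. By Tietze's theorem, there is a continuous function on $X^{[k]}$, bounded by $\sup|F|$, that agrees with $F(\Phi(c),\Phi(wc))$ whenever $c$ and $wc$ lie in $X_\varepsilon^{V_k}$. The exceptional set has measure at most $2^{k+1}\varepsilon$ for $\mu^{[k]}$ and for every $\mu_m$. This gives 3. $\square$

*Proof of Proposition 4.2.* Suppose that it fails for some $w\in U$. By Lemma 4.3(3) there are $\eta>0$ and $m_0$ such that
$$\mu_m\{c:d(\Phi(wc),\Phi(c))>2\eta\}>2\eta\qquad(m\ge m_0). \tag{3}$$
By Lemma 4.3(4) there is a compact neighborhood $\Omega$ of the identity in $U$ such that
$$\mu_m\{c:d(\Phi(gc),\Phi(c))\ge\eta\}\le\eta/2\qquad(g\in\Omega,\ m\ge0). \tag{4}$$
The sequence $A^{-i}(w)$ tends to the identity exponentially fast. So we can fix $L\ge m_0$ such that all the products
$$u=A^{-nL}(w^{b_n})\cdots A^{-2L}(w^{b_2})\,A^{-L}(w^{b_1}),\qquad n\ge1,\quad b_j\in\{0,1\}, \tag{5}$$
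belong to $\Omega$.

Take $n$ large and $m=(n+1)L$. Let $c$ have law $\mu_m$, let $b_1,\dots,b_n$ be independent fair bits, independent of $c$, and define $u$ by (5). Consider the relative positions
$$R=(R_\omega)_{\omega\in V_k},\qquad R_\omega=r(uc_{\mathbf 1},uc_\omega).$$
By Lemma 4.3(2) and Proposition 3.1,
$$H(R\mid c)\le2^k\varepsilon_m\,m. \tag{6}$$

**Claim 1.** *For every $t\ge0$, $\Phi(A^t(uc))$ is almost surely a function of $R$.*

If $g$ is the lift of $\varphi(uc_{\mathbf 1})$, then $\varphi(uc_\omega)=gR_\omega\Lambda$. So
$$\varphi(A^t(uc_\omega))=B^t(g)\,B^t(R_\omega)\Lambda .$$
Thus the projection of $(B^t(R_\omega)\Lambda)_\omega$ to $Y_k^{V_k}$ is a diagonal translate of the cube $\varphi_k(A^t(uc))$. It is therefore a cube with the same image under $\chi$. This proves the claim.

**Claim 2.** *For $1\le j\le n$, the bit $b_j$ can be guessed from $(R,c,b_1,\dots,b_{j-1})$ with probability of error at most $(1-\eta)/2$.*

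By (5) we have
$$A^{jL}(uc)=g_j\,w^{b_j}z_j,$$
where
$$g_j=A^{-(n-j)L}(w^{b_n})\cdots A^{-L}(w^{b_{j+1}})\in\Omega,$$
$$z_j=A^{L}(w^{b_{j-1}})\cdots A^{(j-1)L}(w^{b_1})\,A^{jL}c .$$
The cube $z_j$ is a function of $(c,b_1,\dots,b_{j-1})$. By Lemma 4.3(1), both $z_j$ and $w^{b_j}z_j$ have law $\mu_{m-jL}$ conditionally on all the bits. Moreover $m-jL\ge m_0$.

Let $G_j$ be the event $d(\Phi(wz_j),\Phi(z_j))>2\eta$. It is independent of $b_j$, and its probability exceeds $2\eta$ by (3). Outside $G_j$ we guess $0$. On $G_j$ we guess a value $b$ for which $\Phi(w^bz_j)$ is closest to $\Phi(A^{jL}(uc))$, a point that we know by Claim 1.

On $G_j$ the guess is right unless $d(\Phi(g_jw^{b_j}z_j),\Phi(w^{b_j}z_j))\ge\eta$. By (4), this has probability at most $\eta/2$. So the probability of error is at most
$$\frac{1-2\eta}{2}+\frac\eta2=\frac{1-\eta}{2},$$
and the claim is proved.

Put $\kappa=\log2-h((1-\eta)/2)>0$. By Claim 2, Fano's inequality and the chain rule,
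$$H(b_1,\dots,b_n\mid R,c)\le n(\log2-\kappa).$$
Hence
$$H(R\mid c)\ge H(b_1,\dots,b_n\mid c)-H(b_1,\dots,b_n\mid R,c)\ge\kappa n .$$
Since $m=(n+1)L$ and $\varepsilon_m\to0$, this contradicts (6) for large $n$. $\square$

## 5. Case $A$ is not reduced

**Proposition 5.1.** *$A$ is isomorphic to the product of its core and an expanding toral endomorphism.*

*Proof.* We use induction on $\dim E$, the case $E=\{1\}$ being trivial. A nonzero ideal of a nilpotent Lie algebra meets the center. So the intersection $Z$ of $E$ with the center of $N$ is a nontrivial, rational, $A$-invariant subgroup. The torus $T=Z/(Z\cap\Gamma)$ acts freely on $X$, with quotient $X'=N/Z\Gamma$, and $A$ is expanding on $T$.

Take a Borel section $s_0:X'\to X$. There is a bounded Borel map $v:X'\to\mathfrak z$ such that $As_0(p)=\exp(v(p))s_0(Ap)$. The series
$$\zeta(p)=-\sum_{i\ge0}A^{-i-1}v(A^ip)$$
converges, and $\zeta(Ap)=A\zeta(p)+v(p)$. So the section $s(p)=\exp(\zeta(p))s_0(p)$ satisfies $A\circ s=s\circ A$. Then $(p,t)\mapsto t\,s(p)$ is an isomorphism from $X'\times T$ to $X$.

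The endomorphism of $X'$ has the same core as $A$, with $E/Z$ in the place of $E$. The induction hypothesis applies to it. $\square$

5.1. **End of the proof.**

*Proof of Theorem 1.2.* By [M2, Theorem 1], an expanding toral endomorphism of degree $q$ is isomorphic to the uniform one-sided Bernoulli shift on $q$ symbols. Together with Proposition 5.1 this gives the first assertion, with $q$ equal to $\deg A$ divided by the degree of the core. In particular, the degree and the core determine $A$ up to isomorphism.

Conversely, let $\varphi:X\to Y$ be an isomorphism. The degrees agree, because the conditional measures of $\mu$ on the fibers of $A$ are uniform on $\deg A$ points, and likewise for $B$.

Let $\pi_X$ and $\pi_Y$ be the projections to the cores. By Theorem 1.1, $\pi_Y\circ\varphi$ is affine. Take $\theta$ and $\theta'$ for this map as in Lemma 2.2. They are onto, since the map preserves Haar measure. So $\theta(E)$ is rational and normal, and it equals $\theta'(E)$. As $\theta'$ intertwines the automorphisms, this subgroup is invariant and expanding. The core of $B$ is reduced, so $\theta(E)$ is trivial.

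Hence $\pi_Y\circ\varphi=\bar\varphi\circ\pi_X$ for an affine map $\bar\varphi$ between the cores. The same argument applies to $\varphi^{-1}$. The two affine maps so obtained are mutually inverse almost everywhere, and thus everywhere. $\square$

*Proof of Corollary 1.3.* The map $A$ is expanding exactly when its core is a point, and then it is Bernoulli by Theorem 1.2. Conversely, a one-sided Bernoulli shift isomorphic to $A$ must be uniform on $\deg A$ symbols. Unless $X$ is a point, $A$ is then isomorphic to multiplication by $\deg A$ on the circle, whose core is a point. This proves 1.

For 2, Theorem 1.1 shows that the centralizer consists of affine maps. Such a map sends the base point to one of the finitely many fixed points of $A$, and there are only countably many choices for $\theta$. The last assertion is contained in Theorem 1.2. $\square$

## Appendix A. The Diophantine estimate

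Let $d=\dim M$. We use exponential coordinates with respect to a rational basis $e_1,\dots,e_d$ of $\mathfrak m$. In these coordinates Haar measure is Lebesgue measure. Let
$$\mathfrak k=\{v\in\mathfrak m:\operatorname{Ad}(g)v\in\mathfrak m^u\text{ for all }g\in M\}.$$
This is the largest ideal contained in $\mathfrak m^u$, and it is $B$-invariant.

**Lemma A.1.** *Let $B$ be exact and reduced, and let $Q\subset M$ be compact. There is $C_2$ such that*
$$\operatorname{dist}(\log\delta,\mathfrak k)\ge e^{-C_2m}$$
*for all $m\ge1$ and all $\delta\in B^{-m}\Lambda\cap Q$ with $\delta\ne1$.*

*Proof.* The rational vectors of $\mathfrak k$ span a rational $B$-invariant ideal contained in $\mathfrak m^u$. As $B$ is reduced, $\mathfrak k$ contains no nonzero rational vector.

The subspace $\mathfrak k$ is defined by the equations
$$\big(\operatorname{ad}(e_{i_1})\cdots\operatorname{ad}(e_{i_l})v\big)^s=0,\qquad 0\le l\le d.$$
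The projection $v\mapsto v^s$ has real algebraic entries. So $\mathfrak k$ is the common kernel of finitely many linear forms whose coefficients are integers of a fixed real number field. Let $f$ be the degree of this field.

There are positive integers $q_0,q_1$ such that $q_0\log\Lambda\subset\mathbb Z^d$ and $q_1B^{-1}$ is an integer matrix. Then $p=q_0q_1^m\log\delta$ is a nonzero integer vector of size $O(q_1^m)$. One of our forms, say $\ell$, does not vanish at $p$.

The number $\ell(p)$ is a nonzero algebraic integer, and all its conjugates are $O(q_1^m)$. Its norm has modulus at least one, so $|\ell(p)|\ge c\,q_1^{-(f-1)m}$ for a constant $c>0$. Dividing by $q_0q_1^m$ gives the lemma. $\square$

*Proof of Lemma 3.2.* Let $Q'$ be a closed ball containing $Q$. For $v\in\mathfrak m$, the map
$$P_v(g)=(\operatorname{Ad}(g)v)^s$$
is polynomial of degree at most $d$. The seminorm $v\mapsto\sup_{Q'}\|P_v\|$ vanishes exactly on $\mathfrak k$, so it is comparable to the distance to $\mathfrak k$. By Lemma A.1 there is $C_3$ such that, for every $\delta$ under consideration, some coordinate of $P_{\log\delta}$ reaches modulus $e^{-C_3m}$ on $Q'$.

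We now use the Remez inequality of Brudnyi and Ganzburg [BG]. It implies that a nonzero real polynomial $P$ of degree at most $d$ satisfies
$$\operatorname{Leb}\Big\{g\in Q':|P(g)|\le t\sup_{Q'}|P|\Big\}\le C\,t^{1/d}\qquad(t>0),$$
where $C$ depends only on $d$ and $Q'$. Summing over $\delta$ and using (1), we get
$$\operatorname{Leb}(\mathcal E_m)\le C'(\deg B)^m\,e^{-(C_0-C_3)m/d}.$$
This tends to zero when $C_0>C_3+d\log\deg B$. $\square$

## Appendix B. Examples

In the first example the commutators are invisible to measure theory. Let $N=\mathbb R^2\times\mathbb R$ with the product
$$(p,t)(p',t')=(p+p',\,t+t'+\det(p,p')),$$
and let $\Gamma=\mathbb Z^3$. Put
$$A(p,t)=(A_0p,2t),\qquad A_0=\begin{pmatrix}3&1\\1&1\end{pmatrix}.$$
The eigenvalues of $A_0$ are $2\pm\sqrt2$. So $A$ is exact, $E$ is the center, and the core is $A_0$. By Theorem 1.2, this endomorphism of a Heisenberg manifold is isomorphic to the endomorphism $A_0\times2$ of $\mathbb T^3$.

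In the second example they are completely visible.

**Proposition B.1.** *There are a six-dimensional group $N$, an automorphism $A$ and lattices $\Gamma_q$, $q\ge1$, such that the endomorphisms induced on the $N/\Gamma_q$ are exact, are finite-to-one factors of one another, and are pairwise non-isomorphic. None of them is isomorphic to a toral endomorphism.*

*Proof.* Let $\mathcal O=\mathbb Z[\sqrt2]$ and $\mathcal R=\mathcal O\otimes\mathbb R\simeq\mathbb R^2$. Take $N=\mathcal R^3$ with the product
$$(a,b,c)(a',b',c')=(a+a',\,b+b',\,c+c'+ab'),$$
and define
$$\Gamma_q=\mathcal O\times\mathcal O\times q^{-1}\mathcal O,\qquad A(a,b,c)=\big((2+\sqrt2)a,\ \sqrt2\,b,\ (2+2\sqrt2)c\big).$$
The three multipliers have norms $2$, $-2$ and $-4$, so $A$ is exact.

On the center, $A$ acts irreducibly over $\mathbb Q$ and has the eigenvalue $2-2\sqrt2$, of modulus less than one. A nontrivial $E$ would meet the center, so $A$ is reduced. Note that the subgroup $a=c=0$ is rational, invariant and expanding, but it is not normal.

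The inclusion $\Gamma_1\subset\Gamma_q$ gives a finite-to-one factor map $N/\Gamma_1\to N/\Gamma_q$. The automorphism $(a,b,c)\mapsto(qa,b,qc)$ gives one in the other direction.

The abelianization of $\Gamma_q$ is $\mathbb Z^4\times(\mathbb Z/q\mathbb Z)^2$. So these nilmanifolds are pairwise non-diffeomorphic, and none of them is a torus. The core of an exact toral endomorphism is toral, and the proposition follows from Theorem 1.2. $\square$
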